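# Anosov diffeomorphisms on exotic tori and nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smooth structures on a nilmanifold for which a given Anosov automorphism is conjugate to a smooth Anosov diffeomorphism. We assume that the automorphism preserves the orientations of both invariant bundles and that neither has rank 4. As a consequence, every smooth manifold homeomorphic to $\mathbb T^n$, $n\ge6$, admits an Anosov diffeomorphism. We also remove the expanding endomorphism from the theorem of Farrell and Gogolev on connected sums, and replace their Gromoll group $\Gamma^n_{k+1}$ by $\Gamma^n_k$. For tori this group is optimal.

## 1. Introduction

Smooth means $C^\infty$. The *codimension* of an Anosov diffeomorphism is $k=\min(\dim E^s,\dim E^u)$. Anosov automorphisms of infranilmanifolds are defined as in [FG1], so they fix a base point. The Gromoll filtration of the group of homotopy $n$-spheres is
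$$\Theta_n=\Gamma^n_1=\Gamma^n_2\supseteq\Gamma^n_3\supseteq\cdots,$$
where $\Gamma^n_{k+1}$ is the image of $\pi_k\mathrm{Diff}_\partial(D^{n-k-1})$.

### Previous results

Farrell and Jones [FJ] constructed codimension one Anosov diffeomorphisms on exotic tori $\mathbb T^n\#\Sigma$. Farrell and Gogolev [FG1] proved the following.

> Let $M$ be an infranilmanifold of dimension $n\ge7$ with a codimension $k$ Anosov automorphism that commutes with an expanding endomorphism. If $\Sigma\in\Gamma^n_{k+1}$, then $M\#\Sigma$ admits a codimension $k$ Anosov diffeomorphism.

To my knowledge, these constructions and their products remain the only known examples on exotic infranilmanifolds; see [BT, §1.2] for a recent account. The expanding endomorphism is a real restriction, since some nilmanifolds have Anosov automorphisms but no expanding maps [D, DW].

Farrell and Gogolev also asked about *fake tori*, which are homeomorphic but not PL homeomorphic to $\mathbb T^n$ [FG1, Remark 1.2]. They later constructed expanding maps on some of them [FG2].

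### New results

**Theorem A.** *Let $L$ be a codimension $k$ Anosov automorphism of an $n$-dimensional infranilmanifold $M$, with $n-k\ge5$. For every $\Sigma\in\Gamma^n_k$, the manifold $M\#\Sigma$ has a smooth Anosov diffeomorphism topologically conjugate to $L^2$. If $DL$ preserves the orientations of $E^s$ and $E^u$ at the base point, it has one conjugate to $L$.*

This contains the theorem of [FG1]. Indeed, if $n\ge7$ and $n-k<5$, then $k=n-4$, and $\Gamma^n_{n-3}=0$ by [H].

A *smoothing* of $M$ is a homeomorphism $h:N\to M$ from a smooth manifold. It has a class $\sigma(h)$ in the abelian group $[M,\mathrm{Top}/O]$. Put $X_d=\mathrm{Top}(d)/O(d)$, and let $\iota:X_d\to\mathrm{Top}/O$ be stabilization. We say that $L$ *realizes* $\sigma$ if $h^{-1}Lh$ is a smooth Anosov diffeomorphism for some smoothing $h$ of class $\sigma$.

**Theorem B.** *Let $L$ be an Anosov automorphism of a nilmanifold $M$ of dimension at least 5. Put $s=\dim E^s$ and $u=\dim E^u$. Assume that $L$ preserves the orientations of both bundles, as $L^2$ always does. If $L$ realizes $\sigma$, then there are maps $\gamma_s:M\to X_s$ and $\gamma_u:M\to X_u$ with*
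$$\sigma=\iota\gamma_s+\iota\gamma_u,\qquad \gamma_s\circ L\simeq\gamma_s,\qquad \gamma_u\circ L\simeq\gamma_u .$$
*Conversely, $L$ realizes every such class if $s,u\neq4$. This remains true if $s$ or $u$ equals 4, provided each map to $X_4$ is constant.*

For nonempty $I\subset\{1,\dots,n\}$, let $q_I:\mathbb T^n\to\mathbb T^I\to S^{|I|}$ be the projection followed by the collapse onto the top cell. The torus splits stably into spheres. Hence every $\sigma\in[\mathbb T^n,\mathrm{Top}/O]$ is uniquely a sum $\sum_I\sigma_I\circ q_I$ with $\sigma_I\in\pi_{|I|}(\mathrm{Top}/O)$.

**Theorem C.** *Let $1\le k\le n/2$ and $u=n-k\ge5$.*

1. *$\mathbb T^n\#\Sigma$ admits a codimension $k$ Anosov diffeomorphism if and only if $\Sigma\in\Gamma^n_k$.*
2. *If $k\le2$, every smooth manifold homeomorphic to $\mathbb T^n$ admits a codimension $k$ Anosov diffeomorphism. In particular, every exotic or fake torus of dimension at least 6 admits an Anosov diffeomorphism.*
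3. *If $u$ is even and $k<u$, a smoothing of class $\sigma$ admits a codimension $k$ Anosov diffeomorphism if and only if $\sigma_I\in\Gamma^{|I|}_{|I|-u}$ whenever $|I|>u$.*

For example, Weiss showed that a generator $\Sigma$ of $\Theta_{11}$ is not in $\Gamma^{11}_3$ (see [CS, Appendix]). So $\mathbb T^{11}\#\Sigma$ has Anosov diffeomorphisms of codimensions 1 and 2, and of no other codimension. The codimension 2 examples are not covered by [FG1].

**Corollary D.** *There are two homeomorphic closed smooth 6-manifolds of which exactly one admits an Anosov diffeomorphism. Also, no fake $\mathbb T^5$ admits a codimension 2 Anosov diffeomorphism.*

Codimension one on a fake $\mathbb T^5$ involves a bundle of rank 4 and remains open.

### Method

We realize the exotic manifold as a fibre product of $M$ with a torus bundle, using a map that wraps the unstable leaves very fast around the torus. This is in the spirit of Kirby's torus trick. A homotopy of the classifying map then induces a diffeomorphism whose distortion is bounded in terms of the *speed* of the homotopy, however thin its support is. We make the support so thin that orbits rarely meet it.

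The principle that a bounded, rarely visited defect does not destroy hyperbolicity comes from [FJ, FG1]. Lemma 3.1 is a finite-time version of the small boundary property in [Li].

## 2. Quoted results

The space $X_d$ classifies pairs $(V,\alpha)$, where $V$ is a rank $d$ vector bundle and $\alpha$ is a trivialization of its underlying microbundle. Thus $\alpha$ is a continuous family of germs of homeomorphisms $\alpha_x:(V_x,0)\to(\mathbb R^d,0)$.

**(F1)** [KS, Essay IV; KM]. Let $M$ be closed and smooth, of dimension at least 5. Every element of $[M,\mathrm{Top}/O]$ is the class of a smoothing, and smoothings of the same class agree up to diffeomorphism and isotopy. The class compares the two stable vector bundle structures on the tangent microbundle. In particular,
$$\sigma(hh')=\sigma(h)+\sigma(h')\circ h^{-1}.$$
The group $\pi_i(\mathrm{Top}/O)$ is $0$ for $i\le2$ and $i=4$, is $\mathbb Z/2$ for $i=3$, and is the finite group $\Theta_i$ for $i\ge5$. The map $\pi_i(\mathrm{Top}/O)\to\pi_iBO$ is zero. The class of $M\#\Sigma$ is the composite of the collapse $M\to S^n$ with $\Sigma$.

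**(F2)** [KS, Essay V; BL]. For $d\ge5$, the map $\iota$ is $(d+2)$-connected. Also, the derivative map
$$\mathrm{Homeo}(\mathbb T^d)/\mathrm{Diff}(\mathbb T^d)\to\mathrm{Map}(\mathbb T^d,X_d)$$
is a weak equivalence onto the components that it hits. The source classifies smooth $\mathbb T^d$-bundles with a topological trivialization. For $d\le3$, the space $X_d$ is weakly contractible; the case $d=3$ is [H].

**(F3)** For $i>d\ge5$, the image of $\pi_iX_d\to\Theta_i$ is $\Gamma^i_{i-d}$ [BL; CS, §2.1]. For even $d\ge6$, the group $\pi_iX_d$ is finite for $i<2d-1$ [KR, §1].

**(F4)** Finitely generated torsion-free virtually nilpotent groups have zero Whitehead group [FH1]. Homotopic homeomorphisms onto an infranilmanifold of dimension at least 5 are pseudoisotopic [FH2], so they have the same class.

**(F5)** An Anosov diffeomorphism of a manifold homeomorphic to an infranilmanifold is topologically conjugate to a hyperbolic affine map. On a nilmanifold, that map can be taken to be an automorphism. See [Fr, Ma, De], and [Su] for the purely topological version.

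**(F6)** Holonomic approximation [EM, Theorem 3.1.1]. Let $A\subset W$ be a polyhedron of positive codimension, and let $\theta:TW\to\mathbb R^u$ be a continuous bundle map. There are an arbitrarily $C^0$-small diffeomorphism $\phi$ of $W$ and a smooth map $P$ from a neighbourhood of $\phi(A)$ to $\mathbb R^u$ such that $dP$ is as close to $\theta$ as desired.

## 3. The construction theorem and a hyperbolicity criterion

The *support* of a map to a based space is the closure of the set where it differs from the base point $*$.

For an Anosov diffeomorphism $g$ of $M$, let
$$W_g=M\times\mathbb R\,/\,(z,t+1)\sim(gz,t)$$
be its mapping torus, and identify $M$ with $M\times\{0\}$. The invariant bundles of $g$ define bundles $\mathcal E^s,\mathcal E^u\subset TW_g$.

**Theorem E.** *Let $g$ be a smooth Anosov diffeomorphism of an $n$-manifold $M$ homeomorphic to an infranilmanifold, with $u=\dim E^u\ge5$. Let $\gamma:W_g\to X_u$ have support in an open set $O$ over which $\mathcal E^u$ is trivial. Then there is a smoothing $h:N\to M$ of class $\iota\gamma|_M$ such that $f=h^{-1}gh$ is a smooth Anosov diffeomorphism. If $\mathcal E^s$ is trivial over $W_g$, then the corresponding bundle over $W_f$ is trivial.*

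Sections 3–5 prove Theorem E, and we keep its hypotheses throughout them. Embed $M$ in a Euclidean space $\mathbb R^D$. Let $\eta:TM\to E^s$ be the projection along $E^u$, regarded as a continuous $\mathbb R^D$-valued 1-form.

A compact set $B\subset M$ is **$(\ell,q)$-sparse** if every orbit segment $z,gz,\dots,g^{\ell-1}z$ has at most $q$ terms in $B$. By compactness, some compact neighbourhood of such a set is also $(\ell,q)$-sparse. Sparseness is preserved by $g^{\pm1}$, and the numbers $q$ add under unions.

**Lemma 3.1.** *For all $\ell$ and $\varepsilon>0$ there is an $(\ell,n)$-sparse set whose complement is a finite disjoint union of open sets of diameter less than $\varepsilon$.*

*Proof.* Choose finitely many smooth functions $\varphi_j$ such that the sets $\{\varphi_j>0\}$ cover $M$ and the sets $\{\varphi_j\ge0\}$ have diameter less than $\varepsilon$. Both properties survive small perturbations. We perturb each $\varphi_j$ by a small polynomial of degree at most $n$ on $\mathbb R^D$.

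There are finitely many points of period less than $\ell$. For almost every perturbation, no $\varphi_j$ vanishes at any of them. For every other $z$, the points $g^az$ with $0\le a<\ell$ are distinct.

Fix $0\le a_0<\dots<a_n<\ell$ and indices $j_0,\dots,j_n$. Polynomials of degree at most $n$ take arbitrary values at $n+1$ distinct points. So, away from the periodic points just mentioned,
$$(z,\text{perturbation})\longmapsto\big(\varphi_{j_i}(g^{a_i}z)\big)_{i=0}^n\in\mathbb R^{n+1}$$
is a submersion. Since $\dim M=n$, parametric transversality shows that for almost every perturbation it has no zero.

Thus $B=\bigcup_j\varphi_j^{-1}(0)$ is $(\ell,n)$-sparse for almost every perturbation. Partition $M\setminus B$ according to the least $j$ with $\varphi_j>0$. ∎

**Lemma 3.2.** *Given $C,q\ge1$, there is an $\ell$ with the following property. Let $B$ be $(\ell,q)$-sparse. Consider a sequence of closed Riemannian $n$-manifolds $N$, with smooth maps $\rho:N\to M$ and diffeomorphisms $f:N\to N$. Put $\lambda=\eta\circ D\rho$, and suppose:*

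1. *$\|D\rho\|\le C$ and $\|Df^{\pm1}\|\le C$, and each $\lambda_x:T_xN\to E^s_{\rho x}$ has a right inverse of norm at most $C$.*
2. *Outside $\rho^{-1}(B)$ we have $\rho f=g\rho$ and $\|(D\rho)^{-1}\|\le C$.*
3. *Along the sequence,*
$$\sup_x d(\rho fx,g\rho x)\to0,\qquad \sup_{\|v\|=1}|\lambda(Df\,v)-Dg(\lambda v)|\to0 .$$

*Then $f$ is eventually Anosov. If $\mathcal E^s$ is trivial over $W_g$, then eventually the same holds over $W_f$.*

*Proof.* Enlarge $C$ and choose $\mu>1$ so that $\|\eta\|\le C$ and so that $Dg^j|E^s$ and $Dg^{-j}|E^u$ have norm at most $C\mu^{-j}$ for $j\geq 0$. Choose $\ell$ with
$$C^{-4q-3}\mu^{\ell-q}\ge5 .$$
Below, $o(1)$ refers to the sequence and is uniform in the point and the unit vector.

Let $v\in T_xN$ be a unit vector. For $0\le j\le\ell$ put $v_j=Df^jv$ and $z_j=\rho f^jx$. Iterating (3), using (1) and uniform continuity, gives
$$d(z_j,g^jz_0)=o(1),\qquad \lambda v_j=Dg^j(\lambda v)+o(1).\tag{3.1}$$
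A neighbourhood of $B$ is sparse, so eventually at most $q$ of the points $z_0,\dots,z_{\ell-1}$ lie in $B$.

Let $F=\ker\lambda$, a continuous bundle of rank $u$, and suppose $v\in F$. By (3.1), each $D\rho\,v_j$ is within $o(1)$ of $E^u$. If $z_j\notin B$ for $a\le j<b$, then (2) gives $D\rho\,v_b=Dg^{b-a}D\rho\,v_a$. Hence
$$\|v_b\|\ge C^{-3}\mu^{b-a}\|v_a\|-o(1).$$
There are at most $q+1$ maximal runs of this kind, and each remaining step loses at most a factor $C$. Therefore $\|v_\ell\|\ge5-o(1)$.

By (1), the $F^\perp$-component of any vector $w$ has norm at most $C|\lambda w|$. By (3.1), the $F^\perp$-component of $v_\ell$ is therefore $o(1)$ if $v\in F$. If $v\in F^\perp$, it is at most $C^4\mu^{-\ell}+o(1)\le\frac15+o(1)$.

Write $|v|_1=\|v_F\|$ and $|v|_2=4C^\ell\|v_{F^\perp}\|$. Since $\|Df^\ell\|\le C^\ell$, eventually all tangent vectors satisfy
$$|Df^\ell v|_1\ge4|v|_1-\tfrac14|v|_2,\qquad |Df^\ell v|_2\le\tfrac14|v|_1+\tfrac14|v|_2 .$$
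So $Df^\ell$ maps the cone $\{|v|_2\le|v|_1\}$ strictly into itself and expands it in the norm $\max(|\cdot|_1,|\cdot|_2)$. Likewise $Df^{-\ell}$ strictly preserves and expands the cone $\{|v|_1\le|v|_2\}$. By the cone criterion [KH, §6.4], $f^\ell$ is Anosov, and hence so is $f$.

The bundle $E^s_f$ lies in the second cone. So $\lambda:E^s_f\to\rho^*E^s$ is an isomorphism, with inverse bounded along the sequence. Triviality of $\mathcal E^s$ means that $E^s$ has a trivialization $\beta$ in which the matrix function of $Dg$ is homotopic to the constant identity. In the trivialization $\beta\lambda$, condition (3) shows that the matrix of $Df|E^s_f$ at $x$ is within $o(1)$ of the matrix of $Dg|E^s$ at $\rho x$. So it too is eventually homotopic to the identity. ∎

## 4. Chains with sparse support

By (F1) and (F2), $X_u$ is simply connected. In a CW model of $X_u$ with no 1-cells, the image of $\gamma$ lies in a finite simply connected subcomplex. Thicken this subcomplex to a compact manifold with connected boundary, and let $K$ be the double of that manifold.

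Then $K$ is a closed simply connected manifold. We have $\gamma\simeq\kappa c$, where $\kappa:K\to X_u$ is a based map and $c:W_g\to K$ is smooth with support in $O$. Increasing $D$ if necessary, embed $K$ in $\mathbb R^D$.

For a smooth homotopy $H:M\times[0,1]\to K$, its *speed* is $\sup|\partial_tH|$. We write $\operatorname{supp}H\subset M$ for the projection of its support to $M$. For a smooth map $p:M\to\mathbb R^u$, let $\operatorname{Reg}p$ be the open set where $dp|E^u$ is invertible.

A **chain** consists of smooth maps $c_0,\dots,c_m:M\to K$ and $p_1,\dots,p_{m+1}:M\to\mathbb R^u$, together with smooth homotopies $H_i$ from $c_{i-1}$ to $c_i$, such that:

* **(a)** $\operatorname{supp}H_i\subset\operatorname{Reg}p_i$ for $1\le i\le m$;
* **(b)** $p_i=p_{i+1}$ near $\operatorname{supp}c_i$ for $1\le i\le m$;
* **(c)** $c_m=c_0\circ g$ and $p_{m+1}=p_1\circ g$.

Thus a chain passes from $(c_0,p_1)$ to its pullback by $g$ through two kinds of *moves*. The first homotopes $c$ with support in $\operatorname{Reg}p$. The second changes $p$ away from $\operatorname{supp}c$.

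**Lemma 4.1.** *There is a chain with $\kappa c_0\simeq\gamma|_M$.*

*Proof.* *Step 1: a map $P:W_g\to\mathbb R^u$.* Choose a compact neighbourhood $O'\subset O$ of $\operatorname{supp}c$. Choose a bundle map $\theta:TW_g\to\mathbb R^u$ that is invertible on $\mathcal E^u$ over $O'$. Apply (F6) to the $n$-skeleton of a fine triangulation of $W_g$, and replace the triangulation by its image under $\phi$. After shrinking the domain of $P$, extend it smoothly over $W_g$.

We may assume that each $(n+1)$-simplex meeting $\operatorname{supp}c$ lies in $O'$. On such a simplex, $dP|\mathcal E^u$ is invertible outside a closed ball in the interior. Since $K$ is connected, we can homotope $c$ inside each of these simplices so that it equals $*$ near that ball. Now $dP|\mathcal E^u$ is invertible on all of $\operatorname{supp}c$.

Put $c^t=c(\cdot,t)$ and $p^t=P(\cdot,t)$. Then $(c^1,p^1)=(c^0g,p^0g)$.

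*Step 2: replacing this path by moves.* Let $S_{t,t'}$ be the projection to $M$ of the part of $\operatorname{supp}c$ lying over $[t,t']$. By compactness there is a small $r>0$ such that, whenever $0\le t'-t\le r$, the map $dp^t|E^u$ has uniformly bounded inverse on the $3r$-neighbourhood of $S_{t,t'}$.

Take a finite partition of unity $\chi_j$ subordinate to open balls $D_j$ of radius $r$. Subdivide $[0,1]$ so finely that, for consecutive points $t<t'$, all the maps
$$p^{(j)}=p^t+(\chi_1+\dots+\chi_j)(p^{t'}-p^t)$$
are regular on the $3r$-neighbourhood of $S_{t,t'}$.

Pass from $(c^t,p^t)$ to $(c^{t'},p^t)$ by a move of the first kind. Then replace $p^{(j-1)}$ by $p^{(j)}$, for $j=1,2,\dots$ in turn, as follows.

* If $D_j$ misses $\operatorname{supp}c^{t'}$, the replacement is a move of the second kind.
* Otherwise both maps are regular on the concentric ball of radius $2r$. Homotope $c^{t'}$ inside that ball to make it equal to $*$ on $D_j$. Make the replacement, and then reverse the homotopy.

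This leads to $(c^{t'},p^{t'})$. Repeat for all intervals of the subdivision, and insert trivial moves so that the two kinds alternate. ∎

**Lemma 4.2.**

1. *There is a constant $w_0$, depending only on $K$, with the following property. Let $c:M\to K$ be smooth, let $U$ be a neighbourhood of its support, and let $\ell\ge1$. Then $c$ is homotopic to a map with $(\ell,n)$-sparse support, by a homotopy of speed at most $w_0$ supported in $U$.*
2. *For each $w$ there is $w'$, depending only on $w$ and $K$, with the following property. Let $H$ be a homotopy from $c$ to $c'$ of speed at most $w$, and let $U$ be a neighbourhood of its support. Suppose $S=\operatorname{supp}c\cup\operatorname{supp}c'$ is $(\ell,q)$-sparse. Then there is a homotopy from $c$ to $c'$ of speed at most $w'$ whose support lies in $U$ and is $(\ell,q+n)$-sparse.*

*Proof.* Let $\Pi$ be a smooth Lipschitz retraction onto $K$ from its $\varepsilon$-neighbourhood. Lemma 3.1 gives an $(\ell,n)$-sparse set $B$ with $M\setminus B=\bigsqcup V_j$, where the $V_j$ are as small as we wish. Let $B'$ be a compact $(\ell,n)$-sparse neighbourhood of $B$. Since $\partial V_j\subset B$, there are smooth functions $\chi_j:M\to[0,1]$, supported in $V_j$ and equal to 1 on $V_j\setminus B'$.

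(1) Take the $V_j$ so small that $c$ varies by less than $\varepsilon$ on each, and that those meeting $\operatorname{supp}c$ have closure in $U$. For each $V_j$ meeting $\operatorname{supp}c$, choose $z_j\in V_j$ and a minimal geodesic $\omega_j:[0,1]\to K$ from $c(z_j)$ to $*$. On $V_j$ use the homotopy
$$\Pi\Big(\omega_j(t\chi_j(z))+(1-t\chi_j(z))\big(c(z)-c(z_j)\big)\Big),$$
and keep $c$ fixed elsewhere. The speed is at most $\operatorname{Lip}(\Pi)(\operatorname{diam}K+\varepsilon)$. The final map is supported in $B'$.

(2) By Arzelà–Ascoli there is a finite set of smooth loops at $*$ such that every loop at $*$ of speed at most $w$ is uniformly within $\varepsilon/2$ of one of them. Since $K$ is simply connected, we can fix a smooth based null-homotopy $A(r,t)$ of each of these loops. Here $A(0,\cdot)$ is the loop and $A(1,\cdot)=*$. These choices depend only on $w$ and $K$.

Let $S'$ be a compact $(\ell,q)$-sparse neighbourhood of $S$. Take the $V_j$ so small that:

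* those meeting $S$ lie in $S'$;
* those meeting $\operatorname{supp}H$ have closure in $U$;
* the path $H(z,\cdot)$ varies by less than $\varepsilon/2$ on each.

Suppose $V_j$ meets $\operatorname{supp}H$ but misses $S$. Then the paths $H(z,\cdot)$ for $z\in V_j$ are loops at $*$, all within $\varepsilon$ of a single $A(0,\cdot)$. On $V_j$ replace $H$ by
$$\Pi\Big(A(\chi_j(z),t)+(1-\chi_j(z))\big(H(z,t)-A(0,t)\big)\Big).$$
The new homotopy is smooth, has the same ends, and is supported in $U\cap(B'\cup S')$. Its speed is at most $\operatorname{Lip}(\Pi)(w+2\max_A\sup|\partial_tA|)$. ∎

**Proposition 4.3.** *There are numbers $m,w$, maps $p_1,\dots,p_{m+1}$ and compact sets $Q_i\subset\operatorname{Reg}p_i$ with the following property. For every $\ell$ there is a chain with these $p_i$ such that:*

* *$\kappa c_0\simeq\gamma|_M$;*
* *each $H_i$ has speed at most $w$ and support in $\operatorname{int}Q_i$;*
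* *$\bigcup_i\operatorname{supp}H_i$ is $(\ell,3mn)$-sparse.*

*Proof.* Fix a chain from Lemma 4.1, and compact neighbourhoods $Q_i\subset\operatorname{Reg}p_i$ of $\operatorname{supp}H_i$.

Given $\ell$, apply Lemma 4.2(1) to obtain homotopies $G_i$ from $c_i$ to maps $c_i'$ with $(\ell,n)$-sparse support, for $0\le i<m$. Put $G_m=G_0\circ g$ and $c_m'=c_0'\circ g$. Choose the supports of the $G_i$ so close to those of the $c_i$ that, for $1\le i\le m$, both $G_{i-1}$ and $G_i$ are supported in $\operatorname{int}Q_i$, and $p_i=p_{i+1}$ near $\operatorname{supp}G_i$.

Concatenate smoothly the reverse of $G_{i-1}$, then $H_i$, then $G_i$. The speed of the result is bounded independently of $\ell$. Now apply Lemma 4.2(2) with $q=2n$ and $U=\operatorname{int}Q_i$. ∎

## 5. The fibre product

Compose $\kappa$ with the inclusion of constant maps $X_u\to\mathrm{Map}(\mathbb T^u,X_u)$. By (F2), this gives a smooth $\mathbb T^u$-bundle $\pi:Y\to K$ and a homeomorphism
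$$(\pi,\tau_0):Y\to K\times\mathbb T^u.$$
The vertical tangent bundle, with the microbundle trivialization given by $\tau_0$, is classified by $\kappa\pi$. Since $\kappa$ is based, we may assume that $\tau_0$ is a diffeomorphism on the fibre $Y_*$ over $*$.

Fix the following data:

* a smooth map $\tau:Y\to\mathbb T^u$ homotopic to $\tau_0$ and equal to it on $Y_*$;
* a metric on $Y$ for which $\tau|Y_*$ is an isometry;
* a horizontal distribution for $\pi$.

Let $\operatorname{hor}_y:\mathbb R^D\to T_yY$ be orthogonal projection to $T_{\pi y}K$ followed by horizontal lift. Put $b_y=d\tau\circ\operatorname{hor}_y:\mathbb R^D\to\mathbb R^u$.

For smooth maps $c:M\to K$ and $p:M\to\mathbb R^u$ with $\operatorname{supp}c\subset\operatorname{Reg}p$, and for $R>0$, define
$$N_R(c,p)=\{(z,y)\in M\times Y:\ \pi(y)=c(z),\ \ \tau(y)=Rp(z)\bmod\mathbb Z^u\}.$$
Let $\rho$ be the projection to $M$, and put $\lambda=\eta\circ D\rho$. Give $M\times Y$ and its submanifolds the metric
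$$\|(\xi,\zeta)\|^2=|\xi|^2+R^{-2}|\zeta|^2 .$$
Over $M\setminus\operatorname{supp}c$, the set $N_R(c,p)$ is the graph of the map $Rp$ into $\mathbb T^u=Y_*$. There $\rho$ is a diffeomorphism, and
$$\|(D\rho)^{-1}\|\le1+\sup\|dp\|.\tag{5.1}$$

**Lemma 5.1.** *For large $R$, the set $N=N_R(c,p)$ is a closed smooth $n$-manifold, and $\rho:N\to M$ is homotopic to a homeomorphism of class $\iota\kappa c$.*

*Proof.* On the pullback bundle $c^*Y$ consider the map $\Phi(z,y)=\tau(y)-Rp(z)\in\mathbb T^u$. Over $M\setminus\operatorname{supp}c$ it is a diffeomorphism on each fibre. Over $\operatorname{supp}c$ we have, for $\xi\in E^u$,
$$d\Phi(\xi,\operatorname{hor}_y dc\,\xi)=-R\,(dp-R^{-1}b_y\,dc)\,\xi,\tag{5.2}$$
which is invertible in $\xi$ for large $R$. So $\Phi$ is a submersion, and hence a smooth fibre bundle with fibre $N$. It is homotopic to $\tau_0$, because $p$ takes values in $\mathbb R^u$.

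The homeomorphism $(\rho,\tau_0):c^*Y\to M\times\mathbb T^u$ covers the identity of $M$. Its class is therefore the stabilized class of its vertical tangent bundle, namely $\iota\kappa c\circ\mathrm{pr}_M$. Let $M'\to M$ be a smoothing of class $\iota\kappa c$. By (F1), $c^*Y$ is diffeomorphic to $M'\times\mathbb T^u$, compatibly up to homotopy with the maps to $M\times\mathbb T^u$.

So $c^*Y$ has two homotopic smooth bundle projections to $\mathbb T^u$, with fibres $N$ and $M'$. Both are surjective on $\pi_1$, so both fibres are connected. Compose the projections with the last coordinate $\mathbb T^u\to S^1$, and call the resulting fibres $P_0$ and $P_1$.

The associated infinite cyclic cover is diffeomorphic to both $P_0\times\mathbb R$ and $P_1\times\mathbb R$. Distant lifts of $P_0$ and $P_1$ therefore bound an $h$-cobordism. By (F4) and the $s$-cobordism theorem, there is a diffeomorphism $P_0\to P_1$ commuting up to homotopy with the inclusions. We now have a single manifold with two homotopic bundle projections to $\mathbb T^{u-1}$, again with fibres $N$ and $M'$.

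After $u$ such steps we obtain a diffeomorphism $N\to M'$ commuting up to homotopy with the inclusions in $c^*Y$. Its composite with $M'\to M$ is homotopic to $\rho$. ∎

The next lemma is the main estimate. Its constant does not depend on the derivatives of $H$ in the $M$ direction.

**Lemma 5.2.** *Fix $p$, a compact set $Q\subset\operatorname{Reg}p$, and $w>0$. There is a constant $C_1$ with the following property. Let $H$ be a homotopy from $c$ to $c'$ of speed at most $w$, supported in $\operatorname{int}Q$, and let $\varepsilon>0$. For all sufficiently large $R$ there is a diffeomorphism $\psi:N_R(c,p)\to N_R(c',p)$, equal to the identity over $M\setminus\operatorname{supp}H$, with*
$$\|D\psi^{\pm1}\|\le C_1,\qquad d(\rho\psi,\rho)<\varepsilon,\qquad\|\psi^*\lambda-\lambda\|<\varepsilon .$$

*Proof.* Let $a$ bound $\|(dp|E^u)^{-1}\|$ on $Q$, and let $\delta>0$ be small. Approximate $E^s\oplus E^u$ by a smooth splitting. This gives a smooth distribution $\mathcal D$ with $\|(dp|\mathcal D)^{-1}\|\le2a$ on $Q$. It also gives a smooth $\mathbb R^D$-valued 1-form $\tilde\eta$ that vanishes on $\mathcal D$ and satisfies $\|\tilde\eta-\eta\|\le\delta$.

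Write $c^t=H(\cdot,t)$ and $\dot c=\partial_tH$. Define a time-dependent vector field $Z=(\xi,\zeta)$ on $M\times Y$ by
$$\xi=R^{-1}\Big((dp-R^{-1}b_y\,dc^t)\big|_{\mathcal D_z}\Big)^{-1}b_y(\dot c),\qquad \zeta=\operatorname{hor}_y(\dot c+dc^t\,\xi)$$
for $z\in Q$, and by zero elsewhere. For large $R$ it is well defined and smooth, and it vanishes over $M\setminus\operatorname{supp}H$.

At points of $N_R(c^t,p)$ we have
$$d\pi\,\zeta=\dot c+dc^t\,\xi,\qquad d\tau\,\zeta=R\,dp\,\xi .$$
These are the linearizations of the defining equations, which are regular by (5.2). So $Z+\partial_t$ is tangent to the submanifold $\bigcup_tN_R(c^t,p)\times\{t\}$. Hence the flow $\psi_t$ of $Z$ carries $N_R(c,p)$ to $N_R(c^t,p)$. Put $\psi=\psi_1$.

*Distortion.* The Levi-Civita connection $\nabla$ of our metric on $M\times Y$ does not depend on $R$. As $R\to\infty$, with $H$ and $\mathcal D$ fixed, we have $C^1$ convergence
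$$R\xi\to(dp|\mathcal D_z)^{-1}b_y(\dot c(z,t)),\qquad \zeta\to\operatorname{hor}_y(\dot c(z,t)).$$
The derivatives of these limits in the $Y$ direction are bounded by $2aw\|\nabla b\|$ and $w\|\nabla\operatorname{hor}\|$ respectively.

A unit vector $(v_1,v_2)$ has $|v_1|\le1$ and $|v_2|\le R$. Therefore
$$\|\nabla_{(v_1,v_2)}Z\|\le\big(|\nabla_{v_1}\xi|+R^{-1}|\nabla_{v_1}\zeta|\big)+\big(|\nabla_{v_2}\xi|+R^{-1}|\nabla_{v_2}\zeta|\big).$$
The first bracket is $O(1/R)$. The second is at most $2aw\|\nabla b\|+w\|\nabla\operatorname{hor}\|+o(1)$. By Gronwall's inequality, for large $R$,
$$\|D\psi_t^{\pm1}\|\le C_1:=\exp\big(2aw\|\nabla b\|+w\|\nabla\operatorname{hor}\|+1\big).$$

*The other two estimates.* Since $|\xi|=O(1/R)$, we have $d(\rho\psi,\rho)=O(1/R)$. Since $\tilde\eta(\xi)=0$, Cartan's formula gives
$$\frac d{dt}\psi_t^*\rho^*\tilde\eta=\psi_t^*\big(i_Z\,\rho^*d\tilde\eta\big)=O(1/R).$$
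Thus $\|\psi^*\lambda-\lambda\|\le(1+C_1)\delta+O(1/R)$. Choose first $\delta$ and then $R$. ∎

### Proof of Theorem E

Fix $m,w,p_i,Q_i$ as in Proposition 4.3. For any of the chains given by that proposition, and for large $R$, put $N=N_R(c_0,p_1)$. There are three kinds of diffeomorphisms.

* Lemma 5.2 gives $N_R(c_{i-1},p_i)\to N_R(c_i,p_i)$.
* Condition (b) gives $N_R(c_i,p_i)\to N_R(c_i,p_{i+1})$. This map is the identity over a neighbourhood of $\operatorname{supp}c_i$, and it identifies the two graphs over $M\setminus\operatorname{supp}c_i$. It commutes with $\rho$. By (5.1), its bi-Lipschitz constant depends only on $p_i$ and $p_{i+1}$.
* Condition (c) gives $N_R(c_m,p_{m+1})\to N$, by $(z,y)\mapsto(gz,y)$. Its bi-Lipschitz constant depends only on $g$.

Let $f:N\to N$ be their composite, and put $B=\bigcup_i\operatorname{supp}H_i$.

*The hypotheses of Lemma 3.2.* For large $R$, the norms $\|Df^{\pm1}\|$ are bounded by a constant that does not depend on which chain was chosen. Also $\|D\rho\|\le1$. Outside $\rho^{-1}(B)$ we have $\rho f=g\rho$, and (5.1) holds. Letting $\varepsilon\to0$ and $R\to\infty$ in Lemma 5.2 gives hypothesis (3).

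It remains to bound a right inverse of $\lambda$. Over $M\setminus\operatorname{supp}c_0$, use (5.1). Over $\operatorname{supp}c_0\subset Q_1$, take $\xi^s\in E^s$ and solve
$$(dp_1-R^{-1}b_y\,dc_0)(\xi^s+\xi^u)=0$$
for $\xi^u\in E^u$. Put $\xi=\xi^s+\xi^u$. The vector $(\xi,\operatorname{hor}_ydc_0\,\xi)$ is tangent to $N$, and $\lambda$ maps it to $\xi^s$. For large $R$, its norm is at most $|\xi^s|$ times a constant depending only on $p_1$ and $Q_1$.

So a single constant $C$ works for every chain of Proposition 4.3, provided $R$ is large enough for that chain. We make our choices in this order:

1. Take the $\ell$ that Lemma 3.2 gives for $C$ and $q=3mn$.
2. Take the chain that Proposition 4.3 gives for this $\ell$.
3. Take $\varepsilon$ small, and then $R$ large.

Then $f$ is Anosov, and the assertion about $\mathcal E^s$ holds.

*The conjugacy.* The sequences $(\rho f^jx)_{j\in\mathbb Z}$ are pseudo-orbits of $g$ with error as small as we wish. Shadowing gives a continuous map $h:N\to M$, close to $\rho$, with $hf=gh$. By Lemma 5.1, $h$ is a homotopy equivalence.

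Its lift $\tilde h$ to the universal covers therefore has fibres of uniformly bounded diameter. If $\tilde hx=\tilde hx'$, then the full orbits of $x$ and $x'$ under a lift of $f$ stay a bounded distance apart. Distinct orbits of a hyperbolic affine map of a simply connected nilpotent group never do this. So $x=x'$ by (F5).

Hence $h$ is injective, and it is a homeomorphism by invariance of domain. By Lemma 5.1 and (F4), its class is $\iota\kappa c_0=\iota\gamma|_M$. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Replacing $L$ by $L^{-1}$ if necessary, assume that $u=\dim E^u=n-k$. Let $g=L$ if $DL$ preserves both orientations at the base point, and let $g=L^2$ otherwise.

The base point gives a circle in $W_g$ over which $\mathcal E^s$ and $\mathcal E^u$ are trivial. This circle has a tubular neighbourhood $O\cong\mathbb R^n\times S^1$ that meets $M$ in a ball, and $\mathcal E^u$ is trivial over $O$.

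By (F3), $\Sigma$ is the image of an element of $\pi_nX_u$. Represent that element by a compactly supported map $\alpha:\mathbb R^n\to X_u$. Put $\gamma(x,t)=\alpha(x)$ on $O$, and $\gamma=*$ elsewhere. Then $\iota\gamma|_M$ is the class of $M\#\Sigma$. Theorem E and (F1) give an Anosov diffeomorphism of $M\#\Sigma$ conjugate to $g$. If $g=L$, its square is conjugate to $L^2$. ∎

### Proof of Theorem B: sufficiency

In an invariant framing, $DL$ is a constant matrix $A_s\oplus A_u$, and both blocks have positive determinant. So $\mathcal E^s$ and $\mathcal E^u$ are trivial over $W_L$.

The homotopy $\gamma_u\simeq\gamma_uL$ extends $\gamma_u$ over $W_L$. If $u\ge5$, Theorem E gives a smoothing $h_1:N_1\to M$ of class $\iota\gamma_u$ such that $f_1=h_1^{-1}Lh_1$ is Anosov. The stable bundle of $f_1$ is trivial over its mapping torus. If $u\le4$, then $\gamma_u$ is null-homotopic, and we take $h_1=\mathrm{id}$.

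Now apply the same argument to $f_1^{-1}$ and $\gamma_sh_1$. We obtain a smoothing $h_2:N_2\to N_1$ of class $\iota\gamma_sh_1$ such that $h_2^{-1}f_1h_2$ is Anosov. By (F1), $h_1h_2$ has class $\iota\gamma_u+\iota\gamma_s$. ∎

### Proof of Theorem B: necessity

Suppose that $f=h^{-1}Lh$ is an Anosov diffeomorphism of $N$.

*Product charts.* For $x\in N$, use $\exp_x$ to view the local invariant foliations of $f$ near $0\in E^s_x\oplus E^u_x$. In a uniform neighbourhood of $0$, the stable leaves are graphs over $E^s_x$ and the unstable leaves are graphs over $E^u_x$, all with Lipschitz constant less than $1/2$.

Such a pair of foliations has a product chart $\Psi_x$, defined as follows. Given $(a,b)$, take the point over $a$ on the stable leaf of $0$, and the point over $b$ on the unstable leaf of $0$. Then $\Psi_x(a,b)$ is the intersection of the unstable leaf through the first point with the stable leaf through the second. By the contraction principle and invariance of domain, $\Psi_x$ is a germ of a homeomorphism, and it depends continuously on $x$.

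For $t\in[0,1]$, pull back the unstable foliation by $(a,b)\mapsto(a,tb)$ and the stable foliation by $(a,b)\mapsto(ta,b)$. These are again foliations by graphs with Lipschitz constant less than $1/2$. At $t=0$ they are the coordinate foliations. Their product charts form an isotopy of germs from the identity to $\Psi_x$, continuous in $x$.

We may therefore use $e_x=\exp_x\circ\Psi_x$ in place of $\exp_x$ to identify $TN$ with the tangent microbundle of $N$. The same construction for $L$, together with the invariant framing, gives charts $e'_z:(\mathbb R^s\times\mathbb R^u,0)\to(M,z)$.

*The splitting of the class.* Since $h$ preserves both foliations,
$$(e'_{hx})^{-1}\circ h\circ e_x=\alpha^s_x\times\alpha^u_x,$$
where $\alpha^s$ and $\alpha^u$ are microbundle trivializations of $E^s_f$ and $E^u_f$. Let $\gamma_sh$ and $\gamma_uh$ classify the pairs $(E^s_f,\alpha^s)$ and $(E^u_f,\alpha^u)$. The left side of the equation is the trivialization that defines $\sigma(h)$. So $\sigma(h)=\iota\gamma_s+\iota\gamma_u$.

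*Invariance.* The charts $e_x$ and $e'_z$ restrict to $C^1$ parametrizations of the local unstable manifolds of $x$ and $z$. These parametrizations vary continuously in the $C^1$ topology. In them, $f$ and $L$ become $C^1$ germs $f_x$ and $L_z$ with
$$\alpha^u_{fx}\circ f_x=L_{hx}\circ\alpha^u_x .$$
The germs $v\mapsto t^{-1}f_x(tv)$ join $f_x$ to $Df_x|E^u$. In the same way $L_z$ is joined to $A_u$, and $A_u$ is joined to the identity in $GL_u(\mathbb R)$.

Thus $f^*(E^u_f,\alpha^u)$ is concordant to $(E^u_f,\alpha^u)$. This says that $\gamma_uhf\simeq\gamma_uh$, that is, $\gamma_uL\simeq\gamma_u$. The same argument applies to $\gamma_s$. ∎

### Proof of Corollary D

Let $M$ be the 6-dimensional nilmanifold whose fundamental group is the free 2-step nilpotent group on three generators. Every $A\in GL_3(\mathbb Z)$ lifts to an automorphism of $M$. If $A$ has eigenvalues $\mu_1,\mu_2,\mu_3$, then any lift has eigenvalues $\mu_i$ and $\pm\mu_i^{-1}$. So $M$ has Anosov automorphisms, and all of them have $s=u=3$.

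Suppose that $h:N\to M$ is a smoothing and that $N$ has an Anosov diffeomorphism. By (F5) it is conjugate to an automorphism by some $h':N\to M$. Apply Theorem B to the square of this automorphism. Since $X_3$ is weakly contractible, $\sigma(h')=0$. By Mal'cev rigidity, $h$ is homotopic to the composite of $h'$ with an automorphism. Hence $\sigma(h)=0$ by (F4).

On the other hand, $[M,\mathrm{Top}/O]=H^3(M;\mathbb Z/2)$, because $\Theta_5=\Theta_6=0$. This group is nonzero, since killing one generator retracts $M$ onto the Heisenberg 3-manifold. A smoothing with nonzero class admits no Anosov diffeomorphism.

For codimension 2 on $\mathbb T^5$, the same argument with $X_2$ and $X_3$ gives $\sigma(h)=0$. ∎

## 7. Tori

**Proposition 7.1.** *Let $u\ge5$ and $u<n\le2u$. A class $\sigma\in[\mathbb T^n,\mathrm{Top}/O]$ lifts to $X_u$ if and only if $\sigma_I\in\Gamma^{|I|}_{|I|-u}$ for all $|I|>u$. In particular, the classes that lift form a subgroup.*

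*Proof.* *Step 1: the map $\pi_i\mathrm{Top}(u)\to\pi_iX_u$ is onto for $i\le u$.* We must show that a topologically trivial rank $u$ vector bundle over $S^i$ is trivial. It is stably trivial by (F1), which suffices if $i<u$.

If $i=u$, the bundle is a multiple of $TS^u$ in $\pi_uBO(u)$. For even $u$, its Euler number is zero, so the multiple is zero. For odd $u$, the class $TS^u$ has order at most 2. It is fibre homotopy trivial only when it is trivial, by [MS] and Adams's theorem on Hopf invariant one.

*Step 2: the low components.* The group $\mathrm{Top}(u)$ acts on $X_u$ by changing the trivialization. For $a:\mathbb T^n\to\mathrm{Top}(u)$ and $\gamma:\mathbb T^n\to X_u$ we have
$$\iota(a\cdot\gamma)=\iota(a\cdot*)+\iota\gamma,$$
because $a\times\mathrm{id}$ and $\mathrm{id}\times a$ are conjugate by a rotation of $\mathbb R^{2u}$. Now take $a=a_Iq_I$, where $a_I:S^{|I|}\to\mathrm{Top}(u)$ is based. Acting by $a$ changes only the $I$-component of $\iota\gamma$. If $|I|\le u$, then by Step 1 and (F2) it can change that component arbitrarily.

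Suppose that $\gamma$ is constant on the $(i-1)$-skeleton of the standard cell structure, where $i\le u$. On each $i$-cell $I$ it defines an element $x_I\in\pi_iX_u$. Choose $a_I$ mapping to $-x_I$. Acting by $a_Iq_I$ kills $x_I$ and leaves $\gamma$ unchanged on the other cells of dimension at most $i$. By induction, we can make $\gamma$ constant on the $u$-skeleton without changing the components of $\iota\gamma$ with $|I|>u$.

*Step 3: the high components.* Let $T'$ be $\mathbb T^n$ with its $u$-skeleton collapsed. The maps $q_I$ define a map $T'\to\prod_{|I|>u}S^{|I|}$. The cells of this product outside the wedge have dimension at least $2u+2>n$, so the map deforms into $\bigvee_{|I|>u}S^{|I|}$. The resulting map is a homology isomorphism of simply connected complexes, and hence a homotopy equivalence.

So a map $T'\to X_u$ is given by arbitrary elements $y_I\in\pi_{|I|}X_u$ for $|I|>u$. Its stabilization has components $\iota y_I$. Together with Step 2 and (F3), this proves both directions. ∎

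**Lemma 7.2.** *Let $X$ be simply connected, with $\pi_iX$ finite for $i<n$. Let $L\in SL_n(\mathbb Z)$. Every map $\gamma:\mathbb T^n\to X$ satisfies $\gamma L^j\simeq\gamma$ for some $j\ge1$.*

*Proof.* The space $\mathbb T^n\setminus\{0\}$ has the homotopy type of a finite $(n-1)$-complex. So the set $[\mathbb T^n\setminus\{0\},X]$ is finite. After replacing $L$ by a power, $\gamma L$ and $\gamma$ are homotopic away from $0$.

Hence $\gamma L\simeq\gamma+d$ for some $d\in\pi_nX$, acting through the pinch map $\mathbb T^n\to\mathbb T^n\vee S^n$. The Hurewicz image of $d$ is
$$(\gamma L)_*[\mathbb T^n]-\gamma_*[\mathbb T^n]=0.$$
By Serre's Hurewicz theorem modulo finite groups, $d$ has some finite order $j$. Since $L$ preserves orientation, it commutes with the action of $\pi_nX$. Thus $\gamma L^j\simeq\gamma+jd=\gamma$. ∎

### Proof of Theorem C

*Necessity in (1) and (3).* Let $h:N\to\mathbb T^n$ be a smoothing, and let $f$ be a codimension $k$ Anosov diffeomorphism of $N$. Replace $f$ by $f^2$ or $f^{-2}$. By (F5), it is then conjugate by some $h'$ to an automorphism as in Theorem B, with $s=k$.

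So $\sigma(h')=\iota\gamma_s+\iota\gamma_u$. Both summands lift to $X_u$, because $k\le u$. By Proposition 7.1, their sum lifts as well. Now $h\simeq Ah'$ for some $A\in GL_n(\mathbb Z)$, so $\sigma(h)=\sigma(h')\circ A^{-1}$ also lifts.

Proposition 7.1 gives the condition in (3), with no restriction on the parity of $u$ and also when $k=u$. For $\mathbb T^n\#\Sigma$, the top component of the class is $\Sigma$. Hence $\Sigma\in\Gamma^n_{n-u}=\Gamma^n_k$.

*Sufficiency.* Hyperbolic toral automorphisms with one-dimensional stable bundle exist in every dimension at least 2 [FJ, Lemma 1.1]. Taking a product of $k$ of them and squaring gives an automorphism $L$ of $\mathbb T^n$ with $s=k$ that preserves both orientations. Theorem A now gives (1).

In case (2) we have $n\le u+2$. By (F1) and (F2), every $\sigma$ has a lift $\gamma_u$ to $X_u$, and $\pi_iX_u$ is finite for $i<n$. In case (3), a lift exists by Proposition 7.1, and the same finiteness holds by (F3) because $n\le2u-1$.

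In both cases Lemma 7.2 gives $\gamma_uL^j\simeq\gamma_u$ for some $j\ge1$. By Theorem B with $\gamma_s$ constant, $L^j$ realizes $\sigma$. ∎
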